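\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label={\rm (\arabic*)}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\def\bR{\mathbb R}
\def\bE{\mathbb E}
\def\dist{{\rm dist}}
\def\loc{{\rm loc}}
\def\sy{\mathsf s}
\def\K{\mathcal K}
\def\U{\mathcal U}
\def\J{\mathcal J}

\begin{document}

\title{Spectral decomposition and rapid mixing\\ for generic singular flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $h_0>0$, we prove that an open and dense set of $C^\infty$ flows on a closed three-manifold, singularities allowed, have only finitely many homoclinic classes of entropy at least $h_0$. Each of these classes is strongly positively recurrent and contains a unique measure of largest entropy, which is rapidly mixing. For generic flows, this extends a theorem of Li and Liu from the topological entropy to every positive entropy level. The proof combines a $C^\infty$ connecting lemma for orbit segments that carry entropy with a descent on the entropy level.
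\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A first description of a chaotic flow consists of the pieces into which its ergodic measures split, together with the measure of largest entropy on each piece. Li and Liu \cite{LL} obtained such a description at the top entropy for $C^\infty$ flows on closed three-manifolds, singularities allowed. If the topological entropy is positive, there are finitely many ergodic measures of maximal entropy (MMEs), and for an open and dense set of flows all of them are rapidly mixing. We show that, for an open and dense set of flows, the same picture holds down to any prescribed positive entropy.

\begin{thm}\label{thm.main}
Let $M$ be a closed three-dimensional manifold and let $h_0>0$. There is a $C^\infty$-open and dense set $\U_{h_0}$ of $C^\infty$ vector fields on $M$, singularities allowed, such that for every $X\in\U_{h_0}$:
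\begin{enumerate}
\item only finitely many homoclinic classes of $X$ have entropy at least $h_0$;
\item each of these classes contains exactly one measure whose entropy equals that of the class;
\item each of these measures is rapidly mixing.
\end{enumerate}
In particular, a residual set of vector fields has these properties for all $h_0>0$ at once.
\end{thm}

A \emph{homoclinic class} is an equivalence class of hyperbolic ergodic measures under the homoclinic relation (\S\,\ref{sec.prelim}). Its \emph{entropy} is the supremum of the entropies of its measures. As in \cite{LL}, a measure is \emph{rapidly mixing} if for each $A>0$ there is $m$ such that the correlations of $C^m$ observables $F,G$ are $O(\|F\|_{C^m}\|G\|_{C^m}|t|^{-A})$. The ergodic MMEs are the measures in (2) whose class has entropy $h_{\rm top}(X)$.

\subsection{Homoclinic classes}

Buzzi--Crovisier--Sarig \cite{BCS22} proved that a $C^\infty$ surface diffeomorphism has finitely many homoclinic classes above each positive entropy level. Their proof of this spectral decomposition uses the topology of the plane, and flows do behave differently: Janeiro--Lima \cite{JL} found a transitive three-dimensional flow with two ergodic MMEs, which cannot happen on surfaces.

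For nonsingular three-dimensional flows, Zang \cite{Zan} proved the finiteness of ergodic MMEs. Burguet--Luo--Yang \cite[Theorem F]{BLY} proved the finiteness of the homoclinic classes of entropy at least $h_0$ when $h_0>h_{\rm top}(X)/2$. With singularities, the finiteness of ergodic MMEs is due to Li--Liu and, independently, to Buzzi--Crovisier--Lima--Luo--Yang \cite{BCLLY}. These results hold for all flows, but they concern the upper half of the entropy range. Theorem~\ref{thm.main} covers the whole range, at the price of a generic hypothesis. We make no claim about the flows outside $\U_{h_0}$, and our open set depends on $h_0$.

\subsection{Stable connections}

The first two items of Theorem~\ref{thm.main} use only one generic property. A \emph{saddle} is a hyperbolic periodic orbit of saddle type. We write $p\preceq q$ if $W^u(p)$ and $W^s(q)$ have a transverse intersection.

\begin{dfn}
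A vector field $X$ has property $({\rm C}_b)$ if the following holds for any two saddles $p,q$ whose classes have entropy at least $b$: if $p\preceq q$ holds for the continuations along some sequence $Z_n\to X$, then $p\preceq q$ holds for $X$.
\end{dfn}

\begin{theorema}\label{thm.A}
Let $0<b<h_0$ and let $X$ have property $({\rm C}_b)$. There are finitely many saddles of $X$, whose classes have entropy at least $b$, and a $C^\infty$ neighborhood $\U$ of $X$ with the following property. For each $Y\in\U$, every ergodic measure of $Y$ of entropy at least $h_0$ is homoclinically related to the continuation of one of these saddles.
\end{theorema}

\subsection{Strong positive recurrence}

Strong positive recurrence (SPR) was introduced for diffeomorphisms in \cite{BCS25} and for singular flows in \cite{LL}. Li--Liu proved it for a class whose entropy is positive and equals the topological entropy of its closure \cite[Corollary 15.9]{LL}. Under $({\rm C}_b)$, no assumption on the closure is needed.

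\begin{theorema}\label{thm.B}
Let $b>0$ and let $X$ have property $({\rm C}_b)$. Then every homoclinic class of entropy at least $b$ is SPR.
\end{theorema}

Items (2) and (3) of Theorem~\ref{thm.main} then follow from the symbolic results of \cite{LL}.

\subsection{Plan of the proof}

A measure of entropy $h$ provides two curves, one in an unstable manifold and one in a stable manifold, that are joined by about $e^{hw}$ separated orbit segments of length $w$. We call these segments \emph{chords}. Our aim is to show that two curves with so many chords are always \emph{linked}: the first crosses $W^s(p)$ and the second crosses $W^u(q)$, for saddles $p\preceq q$ taken from a finite list.

Consider unlinked curves with almost the largest possible growth rate of chords. Information about a chord is revealed forward in time only when the images of the first curve are long, and backward in time only when the images of the second are long. If both happen at the same times, the chords visit a Pesin block, and Katok's closing lemma \cite{Kat} links the curves. Otherwise the information is unevenly distributed. We then find a stretch whose forward rate exceeds the critical rate, followed by a stretch whose backward rate exceeds it. By maximality, both stretches are linked. So the chord passes exponentially close to the unstable manifold of one saddle, and later to the stable manifold of another. A $C^\infty$-small perturbation connects these saddles, and $({\rm C}_b)$ links the original curves.

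The main difficulty is that the unevenness may occur at arbitrary time scales, which vary along the chord. We measure the local scale by a depth function and cut the chord at random with a spacing proportional to it.

Several tools come from earlier work. We use Yomdin's theory \cite{Yom} in Burguet's form, with bounded curves \cite{Bur12,Bur24}. The principle that entropy is produced on long unstable curves is central in \cite{Bur24,BLY}. Shortcuts and the comparison of successive returns are classical in connecting lemmas \cite{Man,Hay}. The idea that repetitions carry no information goes back to \cite{ZL}.

\subsection{Outline}

Part~\ref{part.chords} introduces chords and their hyperbolicity. Part~\ref{part.conn} proves the connecting lemma and the main estimate, Proposition~\ref{pro.depth}. Part~\ref{part.app} derives the theorems. Two proofs of a standard nature are given in the appendix.

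\part{Curves and chords}\label{part.chords}

\section{Preliminaries}\label{sec.prelim}

We embed $M$ in $\bR^7$ and extend vector fields to compactly supported ones by a fixed continuous linear operator. Vector fields are $C^\infty$, and so is their convergence. We write $\varphi_t$ for the flow under consideration and $x_t=\varphi_t(x)$.

\subsection{The homoclinic relation}

An ergodic measure is of \emph{saddle type} if it gives no mass to the singularities and has one positive and one negative Lyapunov exponent. By Ruelle's inequality, an ergodic $\nu$ with entropy $h_\nu>0$ is of saddle type, and both exponents have modulus at least $h_\nu$. Almost every $x$ then has smooth strong invariant curves $W^{uu}(x)$ and $W^{ss}(x)$, whose saturations by the flow are the surfaces $W^u(x)$ and $W^s(x)$.

Write $\nu\preceq\nu'$ if $W^u(x)$ and $W^s(x')$ have a transverse intersection for $\nu\times\nu'$-almost every $(x,x')$. The measures are \emph{homoclinically related}, $\nu\sim\nu'$, if also $\nu'\preceq\nu$. Saddles are identified with their invariant measures. We use two standard facts.
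\begin{enumerate}[label={\rm (F\arabic*)}]
\item The relation $\preceq$ is reflexive and transitive (\cite[Proposition 2.11]{BCS22}, \cite[Proposition 10.1]{BCL}; for singular flows see \cite[\S\,5.4]{LL}).
\item\label{F2} If $\nu$ is of saddle type, then for $\nu$-almost every $x$ there are saddles $p_k\sim\nu$ such that compact pieces of $W^s(p_k)$ and $W^u(p_k)$ converge in the $C^1$ topology to the local stable and unstable surfaces of $x$ (\cite{Kat}; for singular flows \cite{LLL} and \cite[Lemma 15.12]{LL}).
\end{enumerate}

For a saddle $p$, the set of $x$ such that $W^u(x)$ meets $W^s(p)$ transversally is invariant, hence null or of full measure. There are countably many saddles. So $\nu$-almost every $x$ is \emph{typical} in the following sense: for every saddle $p$, one such intersection implies $\nu\preceq p$, and likewise with $u$ and $s$ exchanged.

We fix a forward invariant $W^s_\loc(p)$ and a backward invariant $W^u_\loc(p)$, depending continuously on the vector field. Put $W^s_t(p)=\varphi_{-t}W^s_\loc(p)$ and $W^u_t(p)=\varphi_tW^u_\loc(p)$. The continuation of $p$ is again denoted by $p$. A curve \emph{crosses} a surface if they meet transversally at interior points.

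\begin{lem}\label{lem.generic}
A residual set of vector fields has property $({\rm C}_0)$, and hence $({\rm C}_b)$ for all $b$.
\end{lem}
\begin{proof}
Let $\mathcal V$ be an open set on which the continuations of two saddles $p,q$ are defined. The condition $p\preceq q$ defines an open subset of $\mathcal V$, whose boundary is nowhere dense. By second countability, countably many such $(\mathcal V,p,q)$ account for all vector fields and all pairs of saddles. Remove the corresponding boundaries.
\end{proof}

\subsection{SPR classes}

Let $\psi^*_t$ be the scaled linear Poincar\'e flow: $\psi^*_tv$ is the projection of $D\varphi_tv$ on $X(x_t)^\perp$, multiplied by $|X(x)|/|X(x_t)|$. The block ${\rm PES}_\chi(\ell,\varepsilon)$ consists of the nonsingular $x$ with a splitting $X(x)^\perp=N^s\oplus N^u$ such that, for all integers $m$ and $n\ge0$,
\[
\|\psi^*_n|_{\psi^*_mN^s}\|,\ \|\psi^*_{-n}|_{\psi^*_mN^u}\|\le\ell e^{-\chi n+\varepsilon|m|},\qquad
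\angle(\psi^*_mN^s,\psi^*_mN^u)\ge\ell^{-1}e^{-\varepsilon|m|}.
\]
A class $H$ of entropy $h$ is \emph{SPR} \cite[\S\,5.6]{LL} if there is $\chi>0$ such that, for every $\varepsilon>0$, there are a compact subset $\Lambda$ of some ${\rm PES}_\chi(\ell,\varepsilon)$ and numbers $h_1<h$, $\tau>0$ with $\nu(\Lambda)>\tau$ for all $\nu\in H$ with $h_\nu>h_1$.

``Good asymptotics'' is a nondegeneracy condition of Field--Melbourne--T\"or\"ok \cite{FMT} on the periods of the orbits near a homoclinic orbit. We need only the following facts about it.

\begin{thm}[{\cite[Theorems 11.3 and 14.3, Proposition 14.1]{LL}}]\label{thm.LL}
An SPR class of entropy $h$ contains exactly one measure of entropy $h$. If the class contains a saddle with good asymptotics, this measure is rapidly mixing. If a saddle of $X$ has a transverse homoclinic orbit, its continuation has good asymptotics on an open and dense subset of a neighborhood of $X$.
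\end{thm}

\section{Pairs of curves}

\subsection{Bounded curves and parameters}\label{sub.param}

Fix $r\ge2$. A map $\sigma:[-2,2]\to M$ is a \emph{bounded curve} of \emph{speed} $|\sigma|=|\sigma'(0)|>0$ if $|\sigma^{(s)}|\le|\sigma|/10$ for $2\le s\le r$. Then $|\sigma'-\sigma'(0)|\le|\sigma|/5$. Its \emph{center} is $\sigma(0)$ and its \emph{core} is $\sigma([-1,1])$. A map $\vartheta(t)=t_0+lt$ with $|t_0|\le1$ and $0<l\le1/2$ is called a \emph{contraction}. If $\sigma$ is bounded, so is $\sigma\circ\vartheta$.

The next lemma is a variant of \cite[Lemma 12]{Bur24}. It is proved in the appendix.

\begin{lem}\label{lem.rep}
There is $K_r\ge1$ with the following property. Let $g$ be a diffeomorphism of $\bR^7$ with $\|Dg^{\pm1}\|\le L$ and $\delta^{s-1}\|D^sg\|\le L$ for $2\le s\le r$. Let $\sigma$ be a bounded curve of speed at most $\delta$. Then there are at most $K_rL^{3/(r-1)}$ contractions $\vartheta$ such that the intervals $\vartheta([-1,1])$ tile $[-1,1]$ and each $g\circ\sigma\circ\vartheta$ is bounded.
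\end{lem}

Fix $X$, and $\lambda\ge1$ such that $|Y|\le\lambda$ and $\|DY\|\le\lambda$ for all $Y$ near $X$. All entropies are then at most $\lambda$. Choose, in this order, numbers $a,\varepsilon,\eta_0$ as follows:
\[
0<a\le\lambda,\quad \chi=\frac a4,\quad C_1=\frac{100\lambda}{\chi},\quad
0<\varepsilon\le\frac{\chi}{200C_1\lambda},\quad \varepsilon'=2C_1\lambda\varepsilon,\quad 0<\eta_0\le\frac a{16}.
\]
Let $C_0$ be a large absolute constant. Choose $r$ and then $T\ge1$ so large that $\Gamma=K_re^{3\lambda T/(r-1)}$ satisfies $C_0\Gamma^2\le e^{\eta_0T}$. Choose $\delta\in(0,1)$ so that Lemma~\ref{lem.rep} applies to $\varphi_{\pm T}$, with $L=e^{\lambda T}$, for all $Y$ in a neighborhood of $X$. Only such $Y$ are considered from now on.

Multiplying the vector fields by $T$ multiplies $\lambda,a,\chi,\varepsilon',\eta_0$ and all entropies by $T$. It does not change $\varepsilon$, $C_1$ or the relation $\preceq$. So we assume $T=1$.

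\emph{The letter $C$ denotes constants that depend only on $a/\lambda$ and $\varepsilon$.} The constants implied by $O(\cdot)$ and by the word ``large'' may depend on all the parameters. We let $d_0$ be such a large number. From now on a \emph{curve} is a bounded curve of speed at most $\delta$.

\subsection{Chords}

Apply Lemma~\ref{lem.rep} to a curve $\sigma$ and $g=\varphi_1$, and let $\gamma$ be one of the resulting bounded curves. If $|\gamma|\le\delta$, call $\gamma$ a \emph{short child} of $\sigma$. Otherwise split $[-1,1]$ into $\lceil2|\gamma|/\delta\rceil$ equal intervals, and call the corresponding restrictions of $\gamma$ \emph{long children}. Their speeds lie in $[\delta/4,\delta]$. A set of diameter at most $3\delta$ meets at most $7$ of their cores, since $|\gamma(t)-\gamma(t')|\ge\frac45|\gamma||t-t'|$. Thus:
\begin{enumerate}[label={\rm (T\arabic*)}]
\item\label{T1} a curve has at most $\Gamma$ short children, and at most $7\Gamma$ children whose cores meet a given set of diameter at most $3\delta$;
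\item\label{T2} the descendants of generation $k$ have the form $\varphi_k\circ\sigma\circ\vartheta$, with $\vartheta$ affine of slope at most $2^{-k}$, and the intervals $\vartheta([-1,1])$ tile $[-1,1]$.
\end{enumerate}

A \emph{pair} $\pi=(Y,\gamma^+,\gamma^-,w)$ consists of a vector field, two curves and a positive integer $w$. A \emph{chord} of $\pi$ is a point $x$ of the core of $\gamma^+$ such that $x_{w+\theta}$ lies in the core of $\gamma^-$ for some $|\theta|\le\delta/\lambda$. Note that $|x_{t+\theta}-x_t|\le\delta$. A set of chords is \emph{separated} if any two are more than $\delta$ apart at some integer time in $[0,w]$. Let $N(\pi)$ be the largest cardinality of such a set.

For each chord we fix $\theta$ and a chain $\sigma^+_0=\gamma^+,\sigma_1^+,\dots,\sigma^+_w$ of successive children whose cores contain $x_0,\dots,x_w$. An integer $t\ge1$ is a \emph{forward long time} if $\sigma^+_t$ is a long child. The point $x_{w+\theta}$ is a chord of $(-Y,\gamma^-,\gamma^+,w)$. This time reversal defines curves $\sigma^-_t$ through $x_{t+\theta}$, backward long times, and the backward version of every notion below. Let $e^+_t$ and $e^-_t$ be the unit tangent vectors at $x_t$ to $\varphi_t(\gamma^+)$ and $\varphi_{t-w-\theta}(\gamma^-)$.

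\begin{dfn}
An interval $J=[u,v]\subset[0,w]$ with integer endpoints is \emph{forward bad} for the chord $x$ if one of the following holds:
\begin{enumerate}[label={\rm (b\arabic*)}]
\item\label{b1} there is no forward long time in $(u,v]$;
\item\label{b2} $v$ is a forward long time and $|D\varphi_{v-u}e^+_u|\le e^{\chi|J|}$;
\item\label{b3} $|Y(x_t)|\le\delta$ for all $t\in J$;
\item\label{b4} for some real $\tau$ with $2|J|\le\tau\le\min\{u,|J|^3\}$, we have $|x_t-x_{t-\tau}|\le\delta$ for all integers $t\in J$.
\end{enumerate}
It is \emph{bad} if it is forward bad or backward bad.
\end{dfn}

\subsection{Hyperbolicity and shadowing}

Let $\Delta$ be a function on an interval $I$. An orbit segment $(x_t)_{t\in I}$, with unit vectors $e^\pm_t$ whose directions are invariant, is \emph{$\Delta$-hyperbolic} if for all $u\le v$ in $I$ and all real $c_+,c_0,c_-$,
\begin{gather}
|D\varphi_{u-v}e^+_v|,\ |D\varphi_{v-u}e^-_u|\le e^{-\chi(v-u)+\Delta(u)+\Delta(v)},\label{H1}\\
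|c_+e^+_u+c_0Y(x_u)+c_-e^-_u|\ge e^{-\Delta(u)}\max\{|c_+|,|c_0|,|c_-|\}.\label{H2}
\end{gather}

\begin{lem}\label{lem.hyp}
Let $x$ be a chord, $I\subset[0,w]$ an interval, and $D:I\to[d_0,\infty)$ an $\varepsilon$-Lipschitz function such that $|J|\le\min_JD$ for every bad $J\subset I$. Let $I'$ be an interval of times $u$ with $[u-C_1D(u),u+C_1D(u)]\subset I$, and put $\Delta=2C_1\lambda D$.

Then $x$ is $\Delta$-hyperbolic on $I'$. For $u\in I'$, both $\varphi_u(\gamma^+)$ and $\varphi_{u-w-\theta}(\gamma^-)$ contain curves centered at $x_u$ of any speed at most $e^{-\Delta(u)}$. If only the forward bad intervals satisfy the hypothesis, then \eqref{H2} still holds with $c_-=0$.
\end{lem}
\begin{proof}
We first claim that, for $u\le v$ in $I$,
\begin{equation}\label{eq.growth}
\log|D\varphi_{v-u}e^+_u|\ge\chi(v-u)-4\lambda(D(u)+D(v)).
\end{equation}
This is clear if $v-u\le2(D(u)+D(v))$. Otherwise, by \ref{b1}, there is a forward long time $v'\in[v-D(v)-3,v]$. The interval $[\lceil u\rceil,v']$ is too long to be bad, so \ref{b2} fails for it, and \eqref{eq.growth} follows. The same holds backward for $e^-$, which proves \eqref{H1}.

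Let $u\in I'$ and $D=D(u)$. By \ref{b3}, $|Y(x_u)|\ge\delta e^{-\lambda(D+3)}\ge e^{-2\lambda D}$. Suppose that \eqref{H2} fails with $\max|c|=1$, and apply $D\varphi_{C_1D}$. By \eqref{eq.growth}, this map expands $e^+_u$ by at least $e^{88\lambda D}$ and contracts $e^-_u$. It sends $Y(x_u)$ to a vector of norm at most $\lambda$, and the combination in \eqref{H2} to a vector of norm at most $1$. Hence $|c_+|\le e^{-80\lambda D}$. Symmetrically $|c_-|\le e^{-80\lambda D}$. So $|c_0|=1$, and the combination has norm at least $e^{-2\lambda D}/2$, a contradiction. The case $c_-=0$ uses only forward bad intervals.

Finally, let $u-t$ be a forward long time with $0\le t\le D+3$. We have $\|D^s\varphi_t\|=O(e^{s\lambda t})$ for $s\le r$. Restrict $\varphi_t\circ\sigma^+_{u-t}$ by a contraction of slope $l$ so that its center is $x_u$. The result has speed at least $le^{-\lambda t}\delta/5$, and its derivative of order $s$ is $O(l^se^{s\lambda t})$. It is therefore bounded whenever $l\le e^{-4\lambda D}$. The backward case is the same.
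\end{proof}

The following shadowing lemma is proved in the appendix.

\begin{lem}\label{lem.shadow}
Let $(x_t)_{0\le t\le w}$ be $\Delta$-hyperbolic, where $\Delta(t)=d+\varepsilon'\dist(t,\{0,w\})$ and $d\ge d_0$. Let $\gamma^+,\gamma^-$ be curves of speed $e^{-d}$. Suppose that their centers and their unit tangents at the centers are within $e^{-30d}$ of $(x_0,e^+_0)$ and $(x_w,e^-_w)$ respectively. Then $(Y,\gamma^+,\gamma^-,w)$ has a chord $y$ with $|y_t-x_t|\le e^{-d}$ for $0\le t\le w$.
\end{lem}

For a finite set $\Omega$ of chords, let $\mu_\Omega$ be the average over $x\in\Omega$ of the empirical measures of $(x_t)_{0\le t\le w}$.

\begin{lem}\label{lem.measure}
Let $\nu$ be ergodic for $Y$ with $h_\nu\ge a$, and let $\mathcal V$ be a weak neighborhood of $\nu$. For all large $w$ there is a pair $(Y,\gamma^+,\gamma^-,w)$ such that:
\begin{itemize}
\item $\gamma^+\subset W^{uu}(x)$ and $\gamma^-\subset W^{ss}(x')$ for typical points $x,x'$ of $\nu$;
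\item it has a separated set $\Omega$ of chords with $\#\Omega\ge e^{(h_\nu-3\eta_0)w}$ and $\mu_\Omega\in\mathcal V$.
\end{itemize}
\end{lem}
\begin{proof}
The exponents of $\nu$ exceed $\chi$ in modulus. So almost every orbit, with its Oseledets directions, is $\Delta_\nu$-hyperbolic for a measurable function $\Delta_\nu$ that is $\varepsilon'$-Lipschitz along orbits. By \cite{BK} and Egorov's theorem, there are $\delta'>0$, a set $Z$ of typical points with $\nu(Z)>3/4$, and a number $d$ as large as we wish, such that on $Z$:
\begin{itemize}
\item the $(w,2\delta')$-Bowen balls of $\varphi_1$ have measure at most $e^{-(h_\nu-\eta_0)w}$ for all large $w$;
\item $\Delta_\nu\le d$, and both strong manifolds contain curves of speed $e^{-d}$ centered at the point;
\item the empirical measures converge uniformly to $\nu$.
\end{itemize}
The set $Z\cap\varphi_{-w}Z$ has measure greater than $1/2$. So it contains a $(w,2\delta')$-separated set of at least $\frac12e^{(h_\nu-\eta_0)w}$ points. Group these by the value of $(x_0,e^+_0,x_w,e^-_w)$ up to $e^{-30d}$. The number of groups is bounded independently of $w$. Take $\gamma^\pm$ from one member of the largest group, and apply Lemma~\ref{lem.shadow} to every member of that group. For large $d$ this gives $(w,\delta')$-separated chords.

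Let $\Omega$ be a maximal separated subset of them. Each of our chords stays within $\delta$ of an element of $\Omega$ at all integer times. By \ref{T1}, this leaves at most $(7\Gamma)^w\le e^{\eta_0w}$ chains $(\sigma^+_t)$ for each element of $\Omega$. By \ref{T2}, each chain accounts for $O(1/\delta')$ of our chords. This gives the bound on $\#\Omega$. Also $\mu_\Omega\in\mathcal V$ if $d$ and $w$ are large.
\end{proof}

\part{Connections}\label{part.conn}

\section{A connecting lemma}

\begin{pro}\label{pro.connect}
Let $q,p$ be saddles of $X$, and let $Y_n\to X$, $\ell_n\to\infty$ and $c>0$. Write $\ell=\ell_n$ and $\rho=\exp(-\ell^{2/3})$. Suppose that for each $n$ there are orbits $(x_t),(y_t),(z_t)$ of $Y_n$, and Borel sets $F_1,F_2\subset[0,\ell]$ of measure at least $c\ell$ with $\sup F_1<\inf F_2$, such that:
\begin{enumerate}
\item $y_{-2\ell}\in W^u_\loc(q)$ and $z_{3\ell}\in W^s_\loc(p)$;
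\item $|y_t-x_t|\le e^{-c\ell}$ on $F_1$, and $|z_t-x_t|\le e^{-c\ell}$ on $F_2$;
\item $|Y_n(x_t)|\ge\rho$ on $F_1\cup F_2$, and $|x_t-x_{t'+\theta}|\ge\rho$ whenever $t,t'$ lie in the same $F_i$, $|t-t'|\ge3$ and $|\theta|\le1$.
\end{enumerate}
Then $q\preceq p$ holds for a sequence of vector fields $Z_n\to X$.
\end{pro}
\begin{proof}
Assume $q\ne p$, and write $Y=Y_n$. We use scaled flow boxes (see \cite[Lemma 2.1]{LL}). There is $\tau_0\in(0,1)$ such that, whenever $Y(o)\neq0$, the map $\Phi(t,\zeta)=\varphi_t(\exp_o\zeta)$ is an embedding on
\[
\{|t|\le2\tau_0,\ \zeta\perp Y(o),\ |\zeta|\le\tau_0|Y(o)|\}.
\]
Its image contains the ball of radius $\tau_0|Y(o)|/3$ around $o$. If $|Y(o)|\ge\rho$, the derivatives of $\Phi^{\pm1}$ of each order are bounded by a power of $1/\rho$.

\smallskip\noindent\emph{Step 1: two sites with few returns.}
Cut the segments $(y_t)_{-3\ell\le t\le\ell}$, $(x_t)_{0\le t\le\ell}$, $(z_t)_{0\le t\le4\ell}$ and the two saddles into $O(\ell)$ \emph{arcs} of duration at most $\tau_0$. Suppose that an arc comes within $\rho^2$ of both $x_t$ and $x_{t'}$, where $t,t'\in F_i$. Then $|x_t-x_{t'+\theta}|\le(1+e^\lambda)\rho^2<\rho$ for some $|\theta|\le1$, and so $|t-t'|<3$. Hence each arc comes within $\rho^2$ of $x_t$ only for a set of $t\in F_i$ of measure at most $3$.

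Averaging over $F_i$, we find $k$ independent of $n$ and sites $o_i=x_{t_i}$, with $t_i\in F_i$, such that at most $k$ arcs come within $\rho^2$ of $o_i$. Discarding a set of times of bounded measure, we can also require that $o_1,o_2$ be at distance more than $\rho^2$ from the saddles and from each other. The parts of $y$ before time $-3\ell$ and of $z$ after time $4\ell$ are exponentially close to the saddles. So they stay at distance at least $\rho^2/2$ from both sites.

\smallskip\noindent\emph{Step 2: a gap in the returns.}
Fix $2/3<s_0<\dots<s_{k+1}<1$ and put $R_j=\exp(-\ell^{s_j})$. For each site $o=o_i$ there is $j\le k$ such that no arc has its distance to $o$ in $(R_{j+1},R_j]$. Let $R=R_j^2$ and
\[
\mathcal F_i=\Phi(\{|t|\le R,\ |\zeta|\le R\})\subset B(o,R_j).
\]
An arc meeting $\mathcal F_i$ is a segment $\zeta={\rm const}$ in the chart $\Phi$, and it meets $B(o,R_{j+1})$. Hence $|\zeta|\le R_{j+1}\rho^{-O(1)}$ on it.

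Let $\zeta_1,\zeta_2$ be two such values. Take bump functions $\psi$ on $(-1,1)$ with integral $1$, and $\phi$ on the unit disc with $\phi=1$ on the disc of radius $1/2$. The vector field
\[
\partial_t+R^{-1}\psi(t/R)\,\phi(\zeta/R)\,(\zeta_2-\zeta_1)
\]
takes the orbit entering $\mathcal F_i$ at $\zeta_1$ to the exit at $\zeta_2$. For each $m$, its $C^m$ distance to $Y$ on $M$ is at most $R_{j+1}R^{-O_m(1)}$. This tends to $0$, because $s_{j+1}>s_j$.

\smallskip\noindent\emph{Step 3: shortcuts.}
Consider the path that follows $y$ until time $t_1$, then $x$ until time $t_2$, then $z$. Its two jumps lie inside the disjoint boxes $\mathcal F_1$ and $\mathcal F_2$, and it visits these boxes finitely many times. At its first entry into one of them, use Step 2 to leave along its last exit from that box. If the remaining path enters the other box, do the same there. We obtain an orbit of the perturbed field from $q$ to $p$, and the saddles are unchanged. A further arbitrarily small perturbation makes the intersection transverse.
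\end{proof}

\section{Information along chords}

Fix a pair $\pi$, a separated set $\Omega$ of its chords, and the uniform probability $m$ on $\Omega$. In this section and the next, intervals of time have integer endpoints.

Partition $\bR^7$ into cubes of diameter $\delta$, and let $Q_t$ be the cube containing $x_t$. Let $i^+_t$ be the rank of $\sigma^+_t$ among the children of $\sigma^+_{t-1}$ whose cores come within $\delta$ of $Q_t$. Define $i^-_t$ symmetrically. By \ref{T1}, both are at most $7\Gamma$. The \emph{word} of $x$ on $J=[u,v]$ is $\sy_J=(\sy_t)_{u<t\le v}$, where
\[
\sy_t=(Q_{t-1},Q_t,i^+_t,i^-_{t-1}).
\]
The word $\sy_{[0,w]}$ determines $x\in\Omega$. The \emph{prefix} $\sy_{[0,u]}$ determines $\sigma^+_u$, and the \emph{suffix} $\sy_{[v,w]}$ determines $\sigma^-_v$. By the choice of $\Gamma$:
\begin{enumerate}[label={\rm (S)}]
\item\label{S} if $x_{t-1}$ and $x_t$ are known to within $10\delta$, then $\sy_t$ takes at most $e^{\eta_0}$ values; if only one of them is so known, it takes at most $e^{8\lambda}$ values.
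\end{enumerate}
The \emph{forward} and \emph{backward information} of $x$ on $J=[u,v]$ are
\[
\alpha(J)=-\log m(\sy_J\mid\sy_{[0,u]}),\qquad \beta(J)=-\log m(\sy_J\mid\sy_{[v,w]}).
\]
They are nonnegative and additive in $J$, and $\alpha[0,w]=\beta[0,w]=\log\#\Omega$.

A \emph{sub-pair} of $\pi$ is a pair $(Y,c^+,c^-,w')$ with $c^+\subset\varphi_s(\gamma^+)$ and $c^-\subset\varphi_{-s'}(\gamma^-)$ for some real $s,s'\in[0,w-w']$. Let $h\ge a$, $\eta_0\le\eta\le a/16$ and $K\ge1$. In this section we assume that
\begin{equation}\label{eq.sub}
N(\pi')\le Ke^{(h+2\eta)w'}\quad\text{for every sub-pair $\pi'$, of any length $w'$.}
\end{equation}

We need two more notions. A chord is \emph{$d$-regular} on $I$ if $|J|\le d+\varepsilon\,\dist(J,\partial I)$ for every bad $J\subset I$. Next, given $J=[u,v]$, partition $\bR^{14}$ into cubic \emph{cells} of diameter $e^{-\eta|J|}$. Suppose that $v$ is a forward long time for $x$. Consider the $x'\in\Omega$ that have the same prefix $\sy_{[0,u]}$ as $x$, have $v$ as a forward long time, and have $(x'_v,e^+_v(x'))$ in the same cell as $(x_v,e^+_v)$. Let $\mathcal N(J)$ be the number of their different words on $J$.

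\begin{lem}\label{lem.info}
Suppose that $|J|$ is large, independently of $\pi$ and $\Omega$. With probability at least $1-e^{-\eta|J|/2}$, the following hold for $J=[u,v]$, together with the backward versions of the first three.
\begin{enumerate}[label={\rm (I\arabic*)}]
\item\label{I1} $\alpha(J)\le9\lambda|J|$.
\item\label{I2} If $J$ is forward bad, then $\alpha(J)\le a|J|/2$.
\item\label{I3} If $v$ is a forward long time, then $\mathcal N(J)\ge e^{\alpha(J)-16\eta|J|}$.
\item\label{I4} If $x$ is $d$-regular on $J$ and $d\ge d_0$, then for all integers $t\in J$,
\[
\beta[u,t]+\alpha[t,v]\le(h+7\eta)|J|+C\lambda d.
\]
For $J=[0,w]$ this holds with $d=0$, without any regularity.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that, for each prefix, $\sy_J$ takes at most $N$ values on an event $E$. Then $\bE[1_Ee^{\alpha(J)}]\le N$. So, outside a set of probability $e^{-\eta|J|}$, we have $\alpha(J)\le\log N+\eta|J|$ on $E$. With \ref{S}, this gives \ref{I1}.

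For \ref{I2} we fix the prefix and count words in each case, using \ref{S}.
\begin{itemize}
\item In case \ref{b1} there are at most $\Gamma^{|J|}$ chains, hence at most $e^{2\eta|J|}$ words.
\item In case \ref{b2}, the slope of $\sigma^+_v$ relative to $\sigma^+_u$ is at least $e^{-\chi|J|}/6$. By \ref{T2} there are at most $6e^{\chi|J|}$ chains, hence at most $6e^{(\chi+\eta)|J|}$ words.
\item In case \ref{b3}, each $x_{t+1}$ is within $\delta$ of $x_t$. So there are at most $e^{\eta|J|}$ words.
\item In case \ref{b4}, \ref{T2} shows that the prefix determines $x_s$ to within $\delta$ for all real $s\in[0,u-|J|]$. It remains to specify $\tau$ to within $\delta/\lambda$. So there are $O(|J|^3e^{\eta|J|})$ words.
\end{itemize}
In total there are at most $e^{(\chi+3\eta)|J|}$ words, and $\chi+4\eta\le a/2$.

For \ref{I3}, let $E$ be the event that $v$ is a forward long time. For a given prefix, each cell contributes at most $1$ to the conditional expectation of $1_Ee^{\alpha(J)}/\mathcal N(J)$. At most $e^{15\eta|J|}$ cells occur, and Markov's inequality applies.

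For \ref{I4}, we may take $d$ to be an integer, and $d\le|J|$ in view of \ref{I1}. We first show that the set $\mathcal W$ of words on $J$ of the $d$-regular chords satisfies
\begin{equation}\label{eq.words}
\#\mathcal W\le Ke^{(h+3\eta)|J|+C\lambda d}.
\end{equation}
Remove $\lceil2C_1d\rceil$ units of time from each end of $J$, and call the rest $J'$. By \ref{S}, the removed symbols contribute a factor at most $e^{C\lambda d}$. So we may assume $|J'|\ge1$. By Lemma~\ref{lem.hyp}, a $d$-regular chord is $\Delta$-hyperbolic on $J'$, where $\Delta=d'+\varepsilon'\dist(\cdot,\partial J')$ and $d'=4C_1\lambda d$.

Group these chords, up to $e^{-30d'}$, by the value of $(x_t,e^+_t)$ at the left end of $J'$ and of $(x_t,e^-_t)$ at the right end. There are at most $e^{C\lambda d}$ groups. One member of each group provides curves $c^\pm$ of speed $e^{-d'}$ by Lemma~\ref{lem.hyp}, and these form a sub-pair $\pi'$ of length $|J'|$. By Lemma~\ref{lem.shadow}, every member of the group stays within $\delta$ of a chord of $\pi'$. It therefore stays within $2\delta$ of an element of a maximal separated set of such chords. By \ref{S}, the group has at most $N(\pi')e^{\eta|J'|}$ words on $J'$. Now \eqref{eq.sub} gives \eqref{eq.words}.

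Let $\iota(J)=-\log m(\sy_J)$. Direct summation gives
\[
\bE\,e^{\beta[u,t]-\iota[u,t]}\le1,\qquad
\bE\,e^{\alpha[t,v]-\iota[u,v]+\iota[u,t]}\le1,\qquad
\bE\big[1_{\{\sy_J\in\mathcal W\}}e^{\iota[u,v]}\big]\le\#\mathcal W.
\]
Apply Markov's inequality to each with the margin $e^{\eta|J|}$, add the resulting bounds, and take a union over $t$ and $d$. This proves \ref{I4}. For $J=[0,w]$, take $\mathcal W$ to be the set of all words and apply \eqref{eq.sub} to $\pi$ itself.
\end{proof}

\section{The depth of unlinked chords}

A \emph{sequence of pairs} is a sequence $\pi_n=(Y_n,\gamma^+_n,\gamma^-_n,w_n)$ with $Y_n\to X$ and $w_n\to\infty$. Its \emph{rate} is $\liminf w_n^{-1}\log N(\pi_n)$.

\begin{dfn}
The sequence is \emph{$b$-linked} if $X$ has saddles $p\preceq q$, whose classes have entropy at least $b$, such that for infinitely many $n$ the curve $\gamma^+_n$ crosses $W^s_{2w_n}(p)$ and the curve $\gamma^-_n$ crosses $W^u_{2w_n}(q)$. The invariant manifolds are those of $Y_n$.
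\end{dfn}

For a chord and a number $d\ge d_0$, the \emph{depth} at a real time $t\in[0,w]$ is
\[
D_d(t)=\max\Big\{d,\ \max_{J\text{ bad}}\big(|J|-\varepsilon\,\dist(t,J)\big)\Big\}.
\]
It is $\varepsilon$-Lipschitz in $t$. The time $t$ is \emph{$d$-shallow} if $D_d(t)=d$.

\begin{pro}\label{pro.depth}
Let $X$ have property $({\rm C}_b)$, and let $h\ge a$ and $\eta_0\le\eta\le a/16$. Assume that every sequence of pairs of rate greater than $h+\eta$ is $b$-linked. Let $(\pi_n)$ be a sequence that is not $b$-linked, with separated sets of chords $\Omega_n$ such that $\#\Omega_n\ge e^{(h-\eta)w_n}$. Let $\varrho_n(d)$ be the proportion of times that are not $d$-shallow, averaged over $\Omega_n$. Then, for some $d$,
\[
\liminf_{n\to\infty}\varrho_n(d)\le C_2\,\eta/a,
\]
where $C_2$ depends only on $a/\lambda$ and $\varepsilon$.
\end{pro}

We keep these hypotheses for the rest of the section. If a sequence of sub-pairs of $\pi_{n_j}$, with $n_j\to\infty$, is $b$-linked, then so is $(\pi_n)$. Hence there is $K$ such that \eqref{eq.sub} holds for $\pi_n$ for all large $n$. Put $h'=h+20\eta$.

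\subsection{Profiles}

An interval $I$ is \emph{normal} for $x\in\Omega_n$ if the conclusions of Lemma~\ref{lem.info} hold for all $J\subset I$ with $|J|\ge\sqrt{|I|}$. Take indices $n\to\infty$, chords $x\in\Omega_n$ and normal intervals $I=[s,s+\ell]$ with $\ell\to\infty$. By \ref{I1}, along a subsequence the functions
\[
\ell^{-1}\alpha[s,s+\lfloor t\ell\rfloor]\quad\text{and}\quad\ell^{-1}\beta[s,s+\lfloor t\ell\rfloor]
\]
converge uniformly on $[0,1]$ to nondecreasing $9\lambda$-Lipschitz functions $A(t)$ and $B(t)$. We call $(A,B)$ a \emph{profile}.

Suppose that $A$ is differentiable at $t_0\in(0,1)$ and $A'(t_0)>a/2$. Let $W\subset I$ be the interval corresponding to $[t_0-\zeta,t_0+\zeta]$. Given $\varsigma>0$, the following holds for small $\zeta$ and large $n$, by differentiability and \ref{I2}:
\begin{equation}\label{eq.zoom}
\begin{gathered}
\big|\alpha(J)-A'(t_0)|J|\big|\le\varsigma|W|\quad\text{for all }J\subset W,\\
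\text{and every forward bad $J\subset W$ has }|J|\le\varsigma|W|.
\end{gathered}
\end{equation}
The same holds for $B$ and the backward bad intervals.

\begin{lem}\label{lem.profile}
Every profile has the following properties on $(0,1)$.
\begin{enumerate}
\item If $A'(t)>a/2$ and $B'(t)>a/2$, then $A'(t)\le h'$ and $B'(t)\le h'$.
\item There are no $t_1<t_2$ with $A'(t_1)>h'$ and $B'(t_2)>h'$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), the chord is $\varsigma|W|$-regular on $W$ by \eqref{eq.zoom}. Apply \ref{I4} at each endpoint of $W$ and let $\varsigma\to0$.

Suppose that (2) fails. Take $W$ around $t_1$ satisfying \eqref{eq.zoom}, with $\varsigma$ small in terms of $\eta/\lambda$ and $a/\lambda$. We also require $3\zeta<\min\{t_1,\,t_2-t_1,\,1-t_2\}$. Let $u$ be the left end of $W$. By \ref{b1}, there is a forward long time $v$ within $\varsigma|W|+2$ of the middle of $W$. Put $J=[u,v]$ and $\rho=e^{-\eta|J|}$. Then $\alpha(J)\ge(h+19\eta)|J|$.

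\smallskip\noindent\emph{Step 1: a pair of larger rate.}
Apply the last assertion of Lemma~\ref{lem.hyp} on $W$, with the constant function $D=\varsigma|W|$. Since $\varsigma$ is small, it gives
\[
|c_+e^+_v+c_0Y(x_v)|\ge\rho^{1/10}\max\{|c_+|,|c_0|\}.
\]
Let $e\in T_{x_v}M$ be a unit vector orthogonal to $e^+_v$ and $Y(x_v)$. Define the curve $c^-(t)=\exp_{x_v}(\rho^{1/2}te)$.

By \ref{I3}, there are at least $e^{(h+3\eta)|J|}$ chords $x'$ with different words on $J$ and the following properties. They share the curve $\sigma^+_u$ of $x$, their curves $\sigma^+_v(x')$ are long, and $(x'_v,e^+_v(x'))$ is within $\rho$ of $(x_v,e^+_v)$. The curve $\sigma^+_v(x')$ and the surface $\varphi_\theta(\exp_{x_v}te)$, parametrized by $(\theta,t)$, have bounded second derivatives. Their three tangent vectors form a basis whose inverse is $O(\rho^{-1/10})$. By the inverse function theorem they intersect, at parameters within $O(\rho^{9/10})$ of those of $x'_v$ and $x_v$.

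Flow this intersection back to $\sigma^+_u$. By \ref{T2}, we get a point whose orbit stays within $\delta$ of that of $x'$ at the integer times of $J$, and whose parameter on $\sigma^+_u$ lies in $[-5/4,5/4]$. This range is covered by the cores of five restrictions of $\sigma^+_u$. One of them, $c^+$, contains a fifth of our points. These are chords of $\pi'=(Y,c^+,c^-,|J|)$. By \ref{S},
\[
N(\pi')\ge\tfrac15e^{(h+2\eta)|J|}.
\]

So the sequence of pairs $\pi'$ is $b$-linked, by saddles $p\preceq q$. Pass to the corresponding subsequence. Since $c^+\subset\varphi_u(\gamma^+_n)$, the curve $\gamma^+_n$ crosses $W^s_{2w_n}(p)$. Since $c^-$ meets $W^u_{2|J|}(q)$, there is an orbit $y$ with $y_{v-2|J|}\in W^u_\loc(q)$ and $|y_v-x_v|\le2\rho^{1/2}$. Therefore
\[
|y_t-x_t|\le\rho^{1/4}\quad\text{on }F=\big[v,\ v+\lfloor\eta|J|/(5\lambda)\rfloor\big].
\]

\smallskip\noindent\emph{Step 2: times without close returns.}
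Cut $F$ into blocks of length $k=\lceil\sqrt\ell\,\rceil$. By \eqref{eq.zoom}, $\alpha(F)\ge\frac34a|F|$. By \ref{I1} and \ref{I2}, a proportion at least $a/(40\lambda)$ of the blocks do not satisfy \ref{b4}. Let $F_1$ be their union. We claim that
\begin{equation}\label{eq.fresh}
|x_t-x_{t'}|>e^{-10\lambda k}\quad\text{if }t\in F_1,\ t'\in W\text{ and }t'\le t-1.
\end{equation}
Otherwise, with $\tau_1=t-t'$, we have $|x_{t''}-x_{t''-\tau_1}|\le e^{-10\lambda k+\lambda|t''-t|}$ for all real $t''$. Let $\tau$ be the least multiple of $\tau_1$ that is at least $2k$. Either $\tau=\tau_1$ or $\tau<4k$. In both cases
\[
|x_{t''}-x_{t''-\tau}|\le(2k+1)e^{-5\lambda k}\le\delta
\]
for all $t''$ in the block of $t$. Also $\tau\le|W|\le\min\{u,k^3\}$. So this block satisfies \ref{b4}, a contradiction.

The estimate \eqref{eq.fresh} implies condition (3) of Proposition~\ref{pro.connect} for $F_1$. Indeed, $|x_t-x_{t-1}|\le e^\lambda|Y(x_t)|$, and a time shift $|\theta|\le1$ changes distances by a factor at most $e^\lambda$.

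\smallskip\noindent\emph{Step 3: conclusion.}
Repeat both steps around $t_2$, with time reversed. Along a further subsequence we get saddles $p'\preceq q'$, whose classes have entropy at least $b$, such that $\gamma^-_n$ crosses $W^u_{2w_n}(q')$. We also get an orbit $z$ in $W^s(p')$ and a set $F_2$ of later times, with the properties symmetric to those of $y$ and $F_1$. Since $\zeta$ is fixed, $|J|$ and the measures of $F_1,F_2$ are comparable to $\ell$.

Proposition~\ref{pro.connect} applies to $q$ and $p'$, with the left end of $I$ as origin of time. Property $({\rm C}_b)$ then gives $q\preceq p'$ for $X$. Thus $p\preceq q'$, and $(\pi_n)$ is $b$-linked. This contradicts the hypothesis.
\end{proof}

The next lemma says that bad intervals force a loss of information. Put $\kappa=18\lambda/a$.

\begin{lem}\label{lem.loss}
For every $c>0$, the following holds when $n$ and $|I|$ are large. Let $I$ be normal for $x\in\Omega_n$. Assume that $x$ is $d$-regular on $I$ with $d\ge d_0$, or that $I=[0,w_n]$ and $d=0$. Let $\J$ be a family, possibly empty, of disjoint bad intervals in $I$, each of length at least $c|I|$. Then
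\[
\frac a2\sum_{J\in\J}|J|\le(1+\kappa)\big(2h'|I|-\alpha(I)-\beta(I)\big)+C\lambda d+\eta|I|.
\]
\end{lem}
\begin{proof}
Take a sequence of counterexamples. By \ref{I1}, $d/|I|$ is bounded. Pass to a subsequence that defines a profile $(A,B)$, and along which the rescaled families $\J$ converge. Let $\Theta$ be the limit of the error term $C\lambda d/|I|$ of \ref{I4}, and put $E=2h'-A(1)-B(1)$.

By Lemma~\ref{lem.profile}(2), there is $t_*\in[0,1]$ such that $A'\le h'$ almost everywhere on $[0,t_*]$ and $B'\le h'$ almost everywhere on $[t_*,1]$. By \ref{I4}, $B(t_*)+A(1)-A(t_*)\le h'+\Theta$. Hence
\[
\int_0^{t_*}(h'-A')+\int_{t_*}^1(h'-B')\le E+\Theta.
\]
At almost every point of $[0,t_*]$ where $B'>h'$, Lemma~\ref{lem.profile}(1) gives $A'\le a/2$. So $(B'-h')^+\le\kappa(h'-A')$ on $[0,t_*]$. Symmetrically, $(A'-h')^+\le\kappa(h'-B')$ on $[t_*,1]$. Therefore
\[
\int_0^1(h'-A')^++(h'-B')^+=E+\int_0^1(A'-h')^++(B'-h')^+\le(1+\kappa)E+\kappa\Theta.
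\]
On each limit of intervals of $\J$, one of $A'$ and $B'$ has mean at most $a/2$, by \ref{I2}. Since $h'\ge a$, the left-hand side is at least $a/2$ times the total length of these limits. This contradicts the choice of the sequence.
\end{proof}

\subsection{Proof of Proposition~\ref{pro.depth}}

It suffices to prove $\limsup\varrho_n(d_n)\le C\eta/a$ for every sequence $d_n\to\infty$ with $d_n=o(w_n)$. Write $w=w_n$ and $D=D_{d_n}$. For every chord,
\begin{equation}\label{eq.total}
2h'w-\alpha[0,w]-\beta[0,w]\le42\eta w.
\end{equation}

\noindent\emph{Step 1: the two ends.}
By Lemma~\ref{lem.info}, $[0,w]$ is normal with probability tending to $1$. In that case Lemma~\ref{lem.loss}, with $c=\eta/a$, and \eqref{eq.total} show that every bad interval has length at most $C\eta w/a$. In all cases $D\le w$. Thus
\begin{equation}\label{eq.ends}
\lambda\,\bE[D(0)+D(w)]\le C\eta w+o(w).
\end{equation}

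\noindent\emph{Step 2: selecting bad intervals.}
For each time $t$ with $D(t)>d_n$, choose a bad interval $J$ that attains the maximum defining $D(t)$. Then $\dist(t,J)\le|J|/\varepsilon$. Since $D$ is $\varepsilon$-Lipschitz, $|J|\le D\le2|J|$ on $J$. Apply Vitali's covering lemma to the $|J|/\varepsilon$-neighborhoods of these intervals. We get a disjoint family $\J$ of them with
\begin{equation}\label{eq.vitali}
\bE\sum_{J\in\J}|J|\ge\frac\varepsilon9\,\varrho_n(d_n)\,w.
\end{equation}

\noindent\emph{Step 3: random cutting.}
Let $S=\lambda/\eta\ge16$, and let $\omega$ be uniform in $[0,S)$ and independent of the chord. Cut $[0,w]$ at the times $t$ with $\int_0^tdu/D(u)\in\omega+S\mathbb Z$, rounded to integers. Call the resulting intervals \emph{pieces}. Expectations now include $\omega$.

The cuts have density $1/(SD)$. Hence the expected sum of $D$ over the cuts is at most $2w/S$, and each $J\in\J$ is cut with probability at most $1/S$. On a piece $I$ we have $\int_Idu/D\le S+1$, and so $|I|\le(S+1)e^{\varepsilon(S+1)}\min_ID$. It follows that every $J\in\J$ contained in $I$ has $|J|\ge c|I|$, with $c>0$ independent of $n$.

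The chord is $d(I)$-regular on $I$, where $d(I)$ is the larger of the values of $D$ at the ends of $I$. By \eqref{eq.ends},
\begin{equation}\label{eq.cuts}
\lambda\,\bE\sum_Id(I)\le C\eta w+o(w).
\end{equation}

\noindent\emph{Step 4: discarding pieces.}
Discard the pieces that are shorter than $d_n$ or are not normal. Only the first and the last piece can be shorter than $d_n$. Any other discarded piece $I$ contains an interval $J$ for which the conclusions of Lemma~\ref{lem.info} fail, with $|J|^2\ge|I|\ge d_n$. So the expected total length of the discarded pieces is at most
\[
2d_n+w\sum_{k\ge\sqrt{d_n}}k^2e^{-\eta k/2}=o(w).
\]
By \ref{S}, the variables $\alpha[t-1,t]$ and $\beta[t-1,t]$ have bounded second moments. By the Cauchy--Schwarz inequality, the expected sum of $\alpha+\beta$ over the discarded pieces is also $o(w)$.

\smallskip\noindent\emph{Step 5: summation.}
Apply Lemma~\ref{lem.loss} to each remaining piece and the intervals of $\J$ inside it. Add the results and take expectations. By \eqref{eq.total}, \eqref{eq.vitali} and \eqref{eq.cuts},
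\[
\frac a2\Big(1-\frac1S\Big)\frac\varepsilon9\,\varrho_n(d_n)\,w\le C\eta w+o(w).
\]
This proves the proposition. \qed

\part{Applications}\label{part.app}

Let $\K_Y(d,L)$ be the set of points whose orbit under $Y$ is $(d+\varepsilon'|t|)$-hyperbolic on $[-L,L]$ for some choice of $e^\pm$. It is compact, it contains no singularity by \eqref{H2}, and it decreases to $\K_Y(d,\infty)$ as $L\to\infty$. Applying Lemma~\ref{lem.hyp} with $D=D_d$ gives the following.

\begin{enumerate}[label={\rm (K)}]
\item\label{K} Let $t$ be a $d$-shallow time of a chord, at distance at least $2L+C_1d$ from $0$ and $w$. Then $x_t\in\K_Y(2C_1\lambda d,L)$, with the vectors $e^\pm_t$ of the chord. Moreover, the images of $\gamma^\pm$ contain curves of speed $e^{-2C_1\lambda d}$ centered at $x_t$.
\end{enumerate}

\section{Finiteness of homoclinic classes}

\begin{thm}\label{thm.link}
Let $b>0$ and let $X$ have property $({\rm C}_b)$. Put $C_3=2+C_2\lambda/a$. Then every sequence of pairs of rate greater than $\max\{a,\,b+C_3\eta_0\}$ is $b$-linked.
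\end{thm}
\begin{proof}
Let $h$ be the supremum of the rates of the sequences that are not $b$-linked. It is finite by \ref{S}. Suppose that $h>\max\{a,b+C_3\eta_0\}$. Choose a sequence $(\pi_n)$ that is not $b$-linked, with separated sets of chords such that $\#\Omega_n\ge e^{(h-\eta_0)w_n}$. Proposition~\ref{pro.depth} applies with $\eta=\eta_0$. So, along a subsequence, $\lim\varrho_n(d)\le C_2\eta_0/a$ for some $d$.

We may assume that $\mu_{\Omega_n}$ converges to a measure $\mu$, which is invariant for $X$. Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Wal} applies to the time-one maps of $Y_n$, which converge uniformly. It gives $h_\mu\ge h-\eta_0$.

Let $\Lambda_n$ be the set of points $x_t$, where $x\in\Omega_n$ and $t$ is a $d$-shallow time at distance at least $\sqrt{w_n}$ from $0$ and $w_n$. We may assume that these compact sets converge in the Hausdorff topology to a set $\Lambda$. Then $\mu(\Lambda)\ge1-C_2\eta_0/a$. All entropies are at most $\lambda$. Hence $\mu$ has an ergodic component $\nu$ with
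\[
\nu(\Lambda)>0\quad\text{and}\quad h_\nu\ge h-C_3\eta_0>b.
\]

Choose a point $x\in\Lambda$ that is Oseledets regular for $\nu$ and satisfies \ref{F2}. By \ref{K}, along a subsequence there are curves $c^\pm_n$ in the images of $\gamma^\pm_n$ that converge in the $C^1$ topology to regular arcs $c^\pm$ centered at $x$. The tangent vectors of these arcs at $x$ satisfy \eqref{H1} for all times. So $c^+$ is tangent to the unstable direction of $x$, and $c^-$ to the stable direction.

By \ref{F2}, there is a saddle $p\sim\nu$ such that $c^+$ crosses $W^s_{t_0}(p)$ and $c^-$ crosses $W^u_{t_0}(p)$, for some $t_0$. These crossings persist for $c^\pm_n$ and $Y_n$. Since $w_n+t_0+1\le2w_n$ for large $n$, the sequence is $b$-linked with $q=p$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.A}]
In \S\,\ref{sub.param}, take $\lambda\ge b$, $a=b$, any admissible $\varepsilon$, and $\eta_0$ so small that $b+(C_3+3)\eta_0<h_0$. Enumerate the saddles of $X$ whose classes have entropy at least $b$. If the theorem fails, there are $Y_n\to X$ and ergodic measures $\nu_n$ of $Y_n$, of entropy at least $h_0$, such that $\nu_n$ is not related to the continuation of any of the first $n$ of these saddles.

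Lemma~\ref{lem.measure} associates to the $\nu_n$ a sequence of pairs of rate at least $h_0-3\eta_0$. By Theorem~\ref{thm.link} it is $b$-linked, by saddles $p\preceq q$. This relation persists for $Y_n$. The curves of the pairs lie in the invariant manifolds of typical points. So $\nu_n\preceq p\preceq q\preceq\nu_n$ for infinitely many $n$. Thus $\nu_n\sim p$, a contradiction.
\end{proof}

\section{Strong positive recurrence and rapid mixing}

\begin{proof}[Proof of Theorem~\ref{thm.B}]
Let $H$ be a class of entropy $h\ge b$. In \S\,\ref{sub.param}, take $a=h/2$ and any admissible $\varepsilon$. Take $\eta_0$ so small that $\eta=(C_3+4)\eta_0$ satisfies $\eta\le a/16$ and $C_2\eta/a\le1/4$. We claim that, for some $d$,
\begin{equation}\label{eq.spr}
\nu(\K_X(d,\infty))\ge1/2\quad\text{for all }\nu\in H\text{ with }h_\nu\ge h-\eta_0.
\end{equation}

Otherwise there are such measures $\nu_n$, and numbers $L_n\ge1$, with $\nu_n(\K_X(n,L_n))<1/2$. Giving mass less than $1/2$ to a compact set is an open condition. So Lemma~\ref{lem.measure} gives pairs $\pi_n$ for $X$, with $w_n\ge nL_n$, and separated sets $\Omega_n$ such that
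\[
\#\Omega_n\ge e^{(h-\eta)w_n}\quad\text{and}\quad\mu_{\Omega_n}(\K_X(n,L_n))<1/2.
\]
Let $b'=h+\eta_0$. The field $X$ has property $({\rm C}_{b'})$. By Theorem~\ref{thm.link}, every sequence of rate greater than $h+\eta$ is $b'$-linked. The sequence $(\pi_n)$ is not: a link would give $\nu_n\preceq p\preceq q\preceq\nu_n$, and so $p\in H$, although $H$ has entropy less than $b'$.

By Proposition~\ref{pro.depth}, $\liminf\varrho_n(d)\le1/4$ for some $d$. By \ref{K},
\[
\limsup_{n\to\infty}\mu_{\Omega_n}(\K_X(n,L_n))\ge3/4.
\]
This contradiction proves \eqref{eq.spr}.

At a point of $\K_X(d,\infty)$, let $N^u$ and $N^s$ be the projections of $\bR e^+$ and $\bR e^-$ on the normal plane. Put $\Delta(t)=d+\varepsilon'|t|$. By \eqref{H2}, the speed at time $t$, the lengths of the projections of $e^\pm_t$, and the angle between these projections are all at least a constant times $e^{-\Delta(t)}$. With \eqref{H1}, this shows that the compact set $\K_X(d,\infty)$ lies in some ${\rm PES}_{\chi/2}(\ell,6\varepsilon')$.

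These estimates hold for all real times, so they also hold in the original unit of time. In that unit, $\chi=h/8$ does not depend on $\varepsilon$, while $\varepsilon'$ is arbitrarily small. Hence $H$ is SPR.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let $X$ have property $({\rm C}_0)$. Apply Theorem~\ref{thm.A} with $h_0/4$ and $h_0/2$ in place of $b$ and $h_0$. We get saddles $p_1,\dots,p_k$ and an open neighborhood $\U$ of $X$. For each $Y\in\U$, every class of entropy at least $h_0$ contains some $p_i$. This proves (1) on $\U$.

Transverse intersections persist, and $X$ has property $({\rm C}_0)$. So, after shrinking $\U$, the relations $p_i\preceq p_j$ are the same for all $Y\in\U$. We claim that every $Y\in\U$ has property $({\rm C}_{h_0})$. Let $p\sim p_i$ and $q\sim p_j$ be saddles of $Y$, and suppose that $p\preceq q$ along a sequence $Z_n\to Y$. Then $p_i\preceq p_j$ holds for $Z_n$ when $n$ is large. It therefore holds for $Y$, and so does $p\preceq q$.

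By Theorems~\ref{thm.B} and~\ref{thm.LL}, (2) holds on $\U$. The class of each $p_i$ has positive entropy for $X$, so it contains other saddles by \ref{F2}. Thus $p_i$ has a transverse homoclinic orbit. By Theorem~\ref{thm.LL}, after shrinking $\U$ again, all the $p_i$ have good asymptotics on an open and dense subset $\U'$ of $\U$. Then (3) holds on $\U'$.

Let $\U_{h_0}$ be the union of the sets $\U'$ over all such $X$. It is open, and it is dense by Lemma~\ref{lem.generic}. The last assertion follows by intersecting the sets $\U_{1/n}$.
\end{proof}

\appendix
\part*{Appendix: standard proofs}
\addcontentsline{toc}{part}{Appendix: standard proofs}

\section{Supplementary proofs for Part~\ref{part.chords}}

\begin{proof}[Proof of Lemma~\ref{lem.rep}]
The constants $k_i\ge1$ depend only on $r$. Let $\gamma=g\circ\sigma$ and $m=4|\sigma|/(5L)$. Then $m\le|\gamma'|\le\frac32L^2m$. By Fa\`a di Bruno's formula, $|\gamma^{(r)}|\le k_1L^2m$.

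Put $l_0=\frac13(2k_1L^2)^{-1/(r-1)}$. Cut $[-1,1]$ into at most $k_2L^{2/(r-1)}$ intervals $I$ of length at most $2l_0$. The tripled intervals $3I$ lie in $[-2,2]$. Let $P$ be the Taylor polynomial of $\gamma'$ of degree $r-2$ at the middle of $I$. On $3I$,
\[
|(\gamma'-P)^{(j)}|\le\tfrac12ml_0^{-j}\qquad(0\le j\le r-1).
\]
In particular, $m/2\le|P|\le2L^2m$ on $I$. If $|P|$ is not constant, cut $I$ at the points where $|P|/m$ is a power of $2$. Since $|P|^2$ is a polynomial, this gives at most $k_3L^{1/(r-1)}$ intervals $J$. On each of them $\max|P|\le2\min|P|$.

Let $|J|=2l_1$ and $t_0\in J$. Then $\max_J|P|\le3|\gamma'(t_0)|$. By the equivalence of norms on polynomials of degree at most $r-2$,
\[
|\gamma^{(j+1)}|\le k_4\,l_1^{-j}\,|\gamma'(t_0)|\quad\text{on }3J\qquad(1\le j\le r-1).
\]
Cut $J$ into $\lceil10k_4\rceil$ equal intervals $\vartheta([-1,1])$. Each $\vartheta$ is a contraction with $\vartheta([-2,2])\subset3J$. The last estimate, with $t_0=\vartheta(0)$, shows that $\gamma\circ\vartheta$ is bounded.
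\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.shadow}]
Put $\Delta(-1)=\Delta(w+1)=d$. We look for vectors $z_u=(z^+_u,z^0_u,z^-_u)$, for integers $-1\le u\le w+1$, with
\[
\|z_u\|_\infty\le e^{-10\Delta(u)},\qquad z^-_{-1}=z^+_{w+1}=z^0_{w+1}=0.
\]
They define the points
\[
y^{-1}=\gamma^+(e^dz^+_{-1}),\qquad y^u=\exp_{x_u}(z^+_ue^+_u+z^-_ue^-_u),\qquad y^{w+1}=\gamma^-(e^dz^-_{w+1}).
\]
We require that $y^{u+1}=\varphi_{1+z^0_u}(y^u)$ for $0\le u<w$, and that $y^{u+1}=\varphi_{z^0_u}(y^u)$ for $u=-1$ and $u=w$.

Write the equation of index $u$ in the exponential chart at $x_{u+1}$ (at $x_w$ if $u=w$), in the basis $(e^+,Y,e^-)$. It takes the form
\[
(z^+_{u+1},0,z^-_{u+1})=(A_uz^+_u,\ z^0_u,\ B_uz^-_u)+(R^+_u,R^0_u,R^-_u).
\]
Here $A_u$ and $B_u$ are the multipliers of $D\varphi_1$ along $e^+_u$ and $e^-_u$, and both equal $1$ for $u=-1,w$. The remainders depend continuously on the unknowns. They come from quadratic terms and, at the two ends, from the errors of size $e^{-30d}$. By \eqref{H2}, and since the curves $\gamma^\pm(e^d\,\cdot)$ have second derivatives at most $e^d$, the remainders are at most $e^{-16\Delta(u)}$ when $d\ge d_0$.

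The system is equivalent to
\[
z^0_u=-R^0_u,\qquad z^-_u=\sum_{v<u}B_{u-1}\cdots B_{v+1}R^-_v,\qquad z^+_u=-\sum_{v\ge u}(A_u\cdots A_v)^{-1}R^+_v.
\]
The function $\Delta$ is $\varepsilon'$-Lipschitz, and $\varepsilon'\le\chi/100$. So by \eqref{H1} each right-hand side is
\[
O\Big(\sum_ve^{-\chi|u-v|+\Delta(u)-15\Delta(v)}\Big)=O\big(e^{-14\Delta(u)}\big).
\]
This is at most $e^{-10\Delta(u)}$ when $d\ge d_0$. Brouwer's theorem gives a solution. Finally, $\sum_u|z^0_u|=O(e^{-16d})$, so $y^{-1}$ is the required chord.
\end{proof}

\end{document}
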